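\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[amsmath,thmmarks]{ntheorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Map}{Map}

\theoremstyle{plain}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Corollary}[Definition]{Corollary}
\theoremstyle{nonumberplain}
\theorembodyfont{\normalfont}
\newtheorem{Remark}{Remark}
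\newtheorem{Examples}{Examples}
\theoremsymbol{\ensuremath\Box}
\newtheorem{Proof}{Proof}

\title{Torsion in the homology of uniform lattices in buildings of type $\tilde A_d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Garland and Casselman, a uniform lattice in $\Sl_n$ over a non-Archimedean local field has no rational homology in degrees $1,\dots,n-2$. We prove an integral version for congruence lattices in positive characteristic which come from sufficiently ramified division algebras. In these degrees the homology has torsion only at primes dividing an explicit integer, which does not depend on the depth of the level. Moreover, for every prime $\ell$ other than the characteristic, the only Hecke eigenvalues on the cohomology modulo $\ell$ in these degrees are those of the constant function. The proof uses a Lefschetz theorem for moduli spaces of shtukas to move the building from one place to another.
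\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}

A torsion-free uniform lattice in a building of type $\tilde A_d$ is the fundamental group of a finite aspherical complex of dimension $d$. Its rational homology vanishes in degrees $1,\dots,d-1$ by \cite{Gar,Cas}. The integral homology in these degrees consists of finite groups, about which the spectral proofs of this fact say nothing.

Essert \cite{Ess} computes the integral homology of his lattices of type $\tilde A_2$ generated by cyclic Singer groups. All of its torsion is annihilated by $q^2+q+1$. His calculation depends on a very small fundamental domain, so it does not extend to subgroups of large index or to higher dimensions. One would like to know which primes can occur there, and whether new ones keep appearing along a tower of subgroups.

We show that, for a large class of arithmetic lattices in every dimension, the primes lie in an explicit finite set. Away from this set, all quotients in a congruence tower have the homology of a bouquet of $d$-spheres.

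\paragraph{Details} We replace the quotient of the building by a union of flag varieties, one for each simplex. This union is related to a fibre of a proper family of moduli spaces of shtukas over a curve. The remaining strata of the fibre have no compactly supported cohomology in low degrees, so the fibre sees the low-degree cohomology of the lattice. All fibres have the same cohomology, and the fibre over another place $v$ sees a lattice in the building at $v$. Hence a system of Hecke eigenvalues which occurs below the top degree at one place occurs at all the others. But occurring at $v$ determines the eigenvalues at $v$. Finally, Galois representations show that for most primes only constant functions have these eigenvalues.

\paragraph{Previous results} In degree one the question is tied to Serre's congruence subgroup problem, for which see \cite{PR,Rap}. An answer to that problem would not determine the homology in higher degrees. Sublinear growth of homology below the rank is proved for other lattices in \cite{Fra,ABFG}. Calegari and Emerton \cite{CE} treat congruence subgroups of $\Sl_n(\Z)$ in a stable range.

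The closest results concern torsion in the cohomology of Shimura varieties. Boyer \cite{Boy} and Caraiani and Scholze \cite{CS} show that cohomology away from the middle degree is supported on non-generic eigensystems. Ihara's lemma, as conjectured in \cite{CHT}, is a statement of the same kind about automorphic forms modulo $\ell$. Theorem~\ref{th:hecke} below excludes every eigensystem but one, including the reducible and the non-generic ones.

Several of our tools are taken from earlier work. The use of affine strata to bound torsion comes from \cite{Boy,CS}. Proving affineness by ample sections goes back to Deligne and Lusztig \cite{DL}; compare the Hasse invariants of \cite{GK}. The reduction to straight elements is due to He and Nie \cite{HN,He}. Studying arithmetic groups through modular varieties over finite fields is Ihara's idea \cite{Iha}. The last step is a form of Ribet's lemma \cite{Rib}.

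\subsection{Integral homology}

Let $C$ be a smooth, projective, geometrically connected curve over a finite field $\F_q$ of characteristic $p$. Let $K$ be its function field and $P(T)$ the numerator of its zeta function. We write $q_v$ for the size of the residue field at a place $v$.

Let $D$ be a central division algebra over $K$ of degree $n\geq 3$, with a maximal order $\cD$ over $C$. We assume that
\begin{equation}\label{eq:R}\tag{R}
\sum_v\{m\inv_v(D)\}\geq\sqrt n\qquad\text{for all }0<m<n,
\end{equation}
where $\{\cdot\}$ is the fractional part. For $n=3$ this says that $D$ is ramified at four or more places. In general it holds as soon as each of the invariants $1/n$ and $-1/n$ occurs at least $\sqrt n$ times.

Fix a place $\infty$ at which $D$ splits. For an effective divisor $N$ prime to $\infty$, put
\[
\Gamma(N)=\{\gamma\in\cD(C\setminus\{\infty\}):\Nrd(\gamma)=1,\ \gamma\equiv1\bmod N\}.
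\]
This is a uniform lattice in $\Sl_n(K_\infty)$, acting on a building of type $\tilde A_{n-1}$. Let $V$ be a finite set of places containing $\infty$ and the ramified places, and put
\[
\Delta_V=\prod_{j=1}^{n-1}P(q^j)\cdot\prod_{v\in V}|\Gl_n(\F_{q_v})|.
\]

\begin{Theorem}\label{th:main}
Assume \eqref{eq:R}. Let $\Gamma(N)\leq\Gamma\leq\Gamma(0)$, where $N$ is any effective divisor supported on $V\setminus\{\infty\}$. For $0<i<n-1$, the group $H_i(\Gamma;\Z)$ is finite, and every prime dividing its order divides $\Delta_V$.
\end{Theorem}

\begin{Examples}
If $K=\F_q(t)$ and all places in $V$ have degree one, only primes dividing $|\Gl_n(\F_q)|$ can occur. For instance, take $n=q=4$ and let $D$ have invariants $\frac14,\frac14,-\frac14,-\frac14$ at the four finite rational places. For every level supported at these places, $H_1$ and $H_2$ involve no primes other than $2,3,5,7,17$.

Some divisors of $\Delta_V$ do occur. For $N\neq0$, congruence quotients produce $p$-torsion in $H_1(\Gamma(N);\Z)$. They also produce a cyclic quotient of order $(q_v^n-1)/(q_v-1)$ for each place $v$ outside $N$ at which $D$ remains a division algebra.
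\end{Examples}

Bounded-degree cosystolic expanders arise from affine buildings \cite{KKL,EK}. To obtain coboundary expanders from them one needs vanishing of cohomology, which was achieved in degree one in \cite{CL}. Theorem~\ref{th:main} provides it in all degrees along whole congruence towers.

\begin{Corollary}\label{cor:expanders}
Let $n\geq3$ and let $\ell>n+1$ be prime. There is a building $X$ of type $\tilde A_{n-1}$ with torsion-free uniform lattices $\Gamma_1>\Gamma_2>\cdots$ of trivial intersection such that every $\Gamma_j\backslash X$ has the $\F_\ell$-homology of a bouquet of $(n-1)$-spheres. These complexes form a family of bounded-degree coboundary expanders over $\F_\ell$ in all degrees $i\leq n-3$.
\end{Corollary}

\subsection{Hecke operators}

The main step holds for every prime $\ell\neq p$, including the divisors of $\Delta_V$.

\begin{Theorem}\label{th:hecke}
Assume \eqref{eq:R}. Let $N\neq0$ be supported on $V\setminus\{\infty\}$, let $\ell\neq p$ and let $i<n-1$. On $H^i(\Gamma(N);\overline\F_\ell)$, the only eigenvalue of a Hecke operator at a place outside $V$ is its degree.
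\end{Theorem}

\begin{Remark}
We do not bound the $p$-torsion, nor the size of the torsion at the other divisors of $\Delta_V$. Condition \eqref{eq:R} is used only to make a moduli space proper. It excludes algebras ramified at just two places. In particular, it excludes the algebras underlying the known arithmetic examples among Essert's lattices (see \cite{Wit}), and our results say nothing about these.
\end{Remark}

\subsection{Overview}

Section~\ref{sec:lattices} collects what we need about Hecke operators and Galois representations. Section~\ref{sec:shtukas} introduces shtukas, their strata and their ample line bundles. The vanishing theorem for the strata is proved in section~\ref{sec:vanishing} and applied in section~\ref{sec:place} to change the place. Section~\ref{sec:homology} contains the proofs of the results above.

\section{Lattices and Hecke operators}\label{sec:lattices}

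\paragraph{Notation} We fix a prime $\ell\neq p$ and put $\Lambda=\overline\F_\ell$. Cohomology has coefficients in $\Lambda$ unless stated otherwise. Let $\A$ be the adele ring of $K$ and let $G=\Sl_1(D)$.

We fix an effective divisor $N\neq0$. Let $\tilde U\leq D_\A^\times$ be the group of units of $\prod_v\cD_v$ which are congruent to $1$ modulo $N$, and let $U=\tilde U\cap G(\A)$. A place is \emph{good} if it splits $D$ and does not meet $N$. For good $v$ we identify $\cD_v$ with $M_n(\cO_v)$. The letter $V$ denotes a finite set of places containing all those which are not good.

\subsection{Definitions}

Let $W$ be the Coxeter group of type $\tilde A_{n-1}$. It consists of the permutations $w$ of $\Z$ with $w(i+n)=w(i)+n$ and $\sum_{i=1}^n(w(i)-i)=0$. Its generating set is $\Sigma=\{s_j:j\in\Z/n\}$, where $s_j$ exchanges $j$ and $j+1$. We write $|w|$ for the length and $\leq$ for the Bruhat order. For $J\subsetneq\Sigma$, the subgroup $W_J$ is finite.

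For a good place $v$, let $X_v$ be the building of $G(K_v)=\Sl_n(K_v)$ and put
\[
\Gamma_v=G(K)\cap G(K_v)U.
\]
Thus $\Gamma_\infty=\Gamma(N)$. The group $\Gamma_v$ is a uniform lattice. An element $\gamma$ of finite order in $D^\times$ generates a finite field, so $\gamma-1$ is zero or a unit at every place. Since $N\neq0$, it follows that $\Gamma_v$ is torsion-free and acts freely on $X_v$.

For $J\subsetneq\Sigma$, let $P_J$ be the stabiliser of the face of the standard chamber whose vertices have the types $j$ with $s_j\notin J$. By strong approximation,
\[
\cS_J:=\Gamma_v\backslash G(K_v)/P_J=G(K)\backslash G(\A)/U^vP_J,
\]
where $U^v$ is the part of $U$ away from $v$. The cochain complex of $\Gamma_v\backslash X_v$ with coefficients in a ring $R$ is
\begin{equation}\label{eq:cochains}
C^a(R)=\bigoplus_{|J|=n-1-a}\Map(\cS_J,R).
\end{equation}

Let $\T^V$ be the tensor product, over the places outside $V$, of the spherical Hecke algebras of $G$ with coefficients in $\Z_\ell$. It is commutative. If $v\in V$, it acts on \eqref{eq:cochains} and hence on $H^*(\Gamma_v)$.

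\begin{Definition}
An \emph{eigensystem} is a homomorphism $\theta:\T^V\to\Lambda$. It \emph{occurs} in a finite-dimensional module if its generalised eigenspace is non-zero. The \emph{trivial eigensystem} $\theta_0$ is the one on constant functions; it sends each operator to its degree.
\end{Definition}

Taking the generalised eigenspace of $\theta$ is an exact functor, which we denote by a subscript.

A \emph{spectrum} over an algebraically closed field is an unordered $n$-tuple of non-zero elements, up to a common factor. An invertible matrix has a spectrum, given by its eigenvalues. By the Satake isomorphism, an eigensystem amounts to a spectrum $\theta_v$ over $\Lambda$ for each $v\notin V$. For $\theta_0$ this is the \emph{trivial spectrum} $(1,q_v,\dots,q_v^{n-1})$.

Similarly, an irreducible representation of $\Gl_n(K_v)$ with an Iwahori-fixed vector has a spectrum, namely the parameter of a principal series containing it. By Bernstein's theorem \cite{Lus2}, the centre $\mathcal Z_v$ of the Iwahori--Hecke algebra of $G(K_v)$ over $\Z_\ell$ is isomorphic to the spherical Hecke algebra. It acts on the Iwahori-fixed vectors through this spectrum.

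\subsection{Galois representations}

Let $\chi$ be the $\ell$-adic cyclotomic character of $K$, and fix an idele $a$ of positive degree. An \emph{automorphic representation} is an irreducible constituent of the space of smooth $\overline\Q_\ell$-valued functions on $D^\times\backslash D_\A^\times/a^\Z$.

The following combines the Jacquet--Langlands correspondence \cite{BR}, the description of the discrete spectrum of $\Gl_n$ \cite{MW}, and the Langlands correspondence with its local compatibility \cite{Laf}.

\begin{Theorem}\label{th:galois}
For every automorphic representation $\pi$ there are a factorisation $n=mb$ and a continuous irreducible representation $r:\mathrm{Gal}(K)\to\Gl_m(\overline\Q_\ell)$ such that
\[
\rho_\pi=r\otimes(1\oplus\chi\oplus\dots\oplus\chi^{b-1})
\]
has the following properties at each place $v$ which splits $D$.
\begin{itemize}
\item If $\pi_v$ has an Iwahori-fixed vector, every Frobenius element at $v$ has the same spectrum under $\rho_\pi$ as $\pi_v$.
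\item If $\pi_v$ is spherical, then $\rho_\pi$ is unramified at $v$.
\end{itemize}
If $m=1$, then $\pi$ is a character of the reduced norm.
\end{Theorem}

We write $\bar\rho_\pi$ for the semisimplified reduction of $\rho_\pi$. It has finite image.

Let $\tilde I_v\leq\Gl_n(K_v)$ be the standard Iwahori subgroup. The set $\cS_\emptyset$ embeds in $D^\times\backslash D_\A^\times/\tilde U^v\tilde I_va^\Z$. Indeed, an element of $K^\times$ which is a unit everywhere and is congruent to $1$ modulo $N$ equals $1$. The image is a fibre of the reduced norm, so extension by zero commutes with $\T^V$ and $\mathcal Z_v$. In this way we regard functions on the sets $\cS_J$ as automorphic forms.

\begin{Lemma}\label{la:lift}
Let $v\in V$ be good and let $\theta$ occur in $H^*(\Gamma_v)$. Then there is an automorphic representation $\pi$, spherical outside $V$, such that Frobenius elements have the following spectra under $\bar\rho_\pi$: the spectrum $\theta_{v'}$ at every place $v'\notin V$, and the trivial spectrum at $v$.
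\end{Lemma}

\begin{Proof}
The Iwahori--Hecke algebra acts by $G(K_v)$-endomorphisms on $\Z_\ell[G(K_v)/P_\emptyset]$. The kernel of the projection to $\Z_\ell[G(K_v)/P_J]$ is saturated. After inverting $\ell$, it is the sum of the images of the operators $T_s-q_v$ with $s\in J$. It is therefore stable under $\mathcal Z_v$.

So $\mathcal Z_v$ acts by $G(K_v)$-equivariant chain maps on the chain complex of $X_v$. On $H_0(X_v;\Z_\ell)$ it acts through the trivial spectrum. This complex is a free resolution of $\Z_\ell$ over $\Z_\ell\Gamma_v$, so $\mathcal Z_v$ also acts on $H^*(\Gamma_v)$ through the trivial spectrum.

Together with $\theta$, this gives a character of $\T^V\otimes\mathcal Z_v$ occurring in some $\Map(\cS_J,\Lambda)$. Since $\Map(\cS_J,\Z_\ell)$ is free of finite rank, this character is the reduction of one occurring in $\Map(\cS_J,\overline\Q_\ell)$. The latter comes from an automorphic representation $\pi$. Now apply Theorem~\ref{th:galois}.
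\end{Proof}

\section{Shtukas}\label{sec:shtukas}

We put $k=\overline\F_q$ and let $C^\circ\subset C$ be the open set of good places. All moduli stacks carry their reduced structure.

\subsection{Definitions}

For an $\F_q$-scheme $S$ and a bundle $E$ on $C\times S$, let ${}^\tau E$ be the pullback of $E$ under the Frobenius of $S$.

\begin{Definition}
A \emph{shtuka} over $S$ with leg $x\in C^\circ(S)$ consists of
\begin{itemize}
\item a locally free right $\cD\boxtimes\cO_S$-module $E$ of rank one, trivialised along $N\times S$, and
\item an isomorphism $\varphi:{}^\tau E\to E$ outside the graph of $x$ which respects the trivialisation.
\end{itemize}
It is \emph{normalised} if on every geometric fibre the reduced norm of $E$, together with its trivialisation along $N$, is trivial.
\end{Definition}

Near $x$ the order $\cD$ is a matrix algebra. So the position of $\varphi({}^\tau E)$ relative to $E$ is a dominant coweight of $\Gl_n$. Let $\mu=(\mu_1\geq\dots\geq\mu_n)$ have sum zero, and let $Y_\mu\to C^\circ$ be the stack of normalised shtukas for which this position is at most $\mu$. Being normalised is an open and closed condition, since the reduced norm is a Frobenius-fixed point of a generalised Jacobian.

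We use the following standard facts; see \cite{Var}, \cite{VL}, and \cite{AH,AHa} for the group schemes needed here.
\begin{enumerate}
\item $Y_\mu$ is a separated Deligne--Mumford stack, locally of finite type. \'Etale locally over $C^\circ$, it is isomorphic to the product of $C^\circ$ with the Schubert variety of $\mu$ in the affine Grassmannian.
\item A Hecke operator at a good place $v$ is given by a finite \'etale correspondence over $C^\circ\setminus\{v\}$.
\item Shtukas for which $\varphi$ is an isomorphism everywhere are locally constant and come from $\cD$-modules over $\F_q$. The normalised ones are classified by $G(K)\backslash G(\A)/U$.
\item Replacing $N$ by a multiple, which we call \emph{raising the level}, replaces $Y_\mu$ by a finite \'etale Galois cover whose group is a $p$-group.
\end{enumerate}
By the last fact, the cohomology at the old level is the direct summand of invariants in the cohomology at the new level. We may therefore raise the level freely when proving vanishing statements.

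\begin{Theorem}[Lau \cite{Lau}; see also \cite{CKP}]\label{th:lau}
The morphism $Y_\mu\to C^\circ$ is proper if
\[
\sum_v\{m\inv_v(D)\}>\mu_1+\dots+\mu_m\qquad\text{for all }0<m<n.
\]
\end{Theorem}

\subsection{Flags and strata}

Fix a good place $v$, a uniformiser $t$ at $v$ and a point $x\in C^\circ(k)$ above $v$. Put $Q=q_v$, and let $\sigma$ be the $Q$-th power Frobenius of the base $S$. We consider shtukas with leg $x$.

The completion of $E$ along $x$ is $M^{\oplus n}$, where $M$ is a locally free $\cO_S[[t]]$-module of rank $n$. The iterate $\varphi^{\deg v}$ gives an isomorphism
\[
\Phi:\sigma^*M[1/t]\to M[1/t].
\]
For a lattice $L\subset M[1/t]$, we write $\Phi L$ for the image of $\sigma^*L$. The lattice $\Phi M$ is the one defined by $\varphi({}^\tau E)$.

\paragraph{Construction} Every lattice $L\subset M[1/t]$ defines a new shtuka $E_L$ with leg $x$. It agrees with $E$ away from $v$ and has the lattice $L$ at $x$. Its lattices at the other points above $v$ are obtained from $L$ by applying $\varphi$ successively. If $E$ is normalised and $L$ has the same volume as $M$, then $E_L$ is normalised.

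\begin{Definition}
A \emph{flagged shtuka} is a normalised shtuka with leg $x$, together with a chain of lattices $M_\bullet=(M_j)_{j\in\Z}$ such that $M_0=M$, each $M_j/M_{j-1}$ is a line bundle, and $M_{j+n}=t^{-1}M_j$.
\end{Definition}

Two such chains $M_\bullet,M'_\bullet$ over a field, of the same volume, have a \emph{position} $\pos(M_\bullet,M'_\bullet)=w\in W$. This means that there are vectors $e_i$ with $e_{i+n}=t^{-1}e_i$ such that $M_j$ is spanned by the $e_i$ with $i\leq j$, and $M_j'$ by the $e_{w(i)}$ with $i\leq j$.

Let $Z_w$ and $\bar Z_w$ be the stacks of flagged shtukas with
\[
\pos(M_\bullet,\Phi M_\bullet)=w\qquad\text{and}\qquad\pos(M_\bullet,\Phi M_\bullet)\leq w,
\]
respectively. These are the Kottwitz--Rapoport strata at Iwahori level and their closures. By the local model theorem \cite{AHa}, the stack $Z_w$ is smooth of pure dimension $|w|$. We call $w$ \emph{proper} if $\bar Z_w$ is proper over $k$. Every element below a proper element is proper. If $v\in V$, then $\T^V$ acts on the cohomology of all these stacks, compatibly with restriction.

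We write $\simeq$ for an isomorphism of functors on perfect schemes. Such an isomorphism preserves \'etale cohomology and properness. Over a perfect base, $L\mapsto\Phi L$ is a bijection on lattices.

\begin{Lemma}\label{la:spherical}
Let $J\subsetneq\Sigma$ and $Z_J=\bigcup_{w\in W_J}Z_w$. Then
\[
Z_J\simeq\coprod_{\cS_J}\mathrm{Fl}_J,
\]
where $\mathrm{Fl}_J$ is the flag variety of the reductive quotient of $P_J$. On each component, $Z_w$ is the Deligne--Lusztig variety of $w$. These identifications respect the inclusions between the $Z_J$ and the Hecke correspondences away from $v$.
\end{Lemma}

\begin{Proof}
A flagged shtuka lies in $Z_J$ if and only if $\Phi M_j=M_j$ whenever $s_j\notin J$. For such $j$, the map $\varphi$ is an isomorphism everywhere on $E_{M_j}$, so this shtuka comes from $\F_q$. Hence $M[1/t]$ comes from a $K_v$-vector space, and the stable lattices come from $\cO_v$-lattices in it.

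The data left after forgetting the other lattices are therefore classified by $G(K)\backslash G(\A)/U^vP_J=\cS_J$. The other lattices form arbitrary complete flags in the quotients of consecutive stable lattices, and $\Phi$ acts on these flags as the usual Frobenius.
\end{Proof}

In particular, all elements of the groups $W_J$ are proper.

\subsection{Ample line bundles}

We write classes of line bundles additively. For a lattice $L$, put
\[
\delta(L)=\det(L/L')-\det(\Phi L/L'),
\]
where $L'$ is any lattice contained in both $L$ and $\Phi L$. Let $\delta_j=\delta(M_j)$, and let $\lambda_j$ be the class of $M_j/M_{j-1}$. These classes have period $n$ in $j$. Since $\sigma^*$ multiplies classes by $Q$, we have
\begin{equation}\label{eq:delta}
\delta_{j-1}-\delta_j=(Q-1)\lambda_j.
\end{equation}
Moreover $\det R\Gamma(C,{}^\tau E_L)=q\det R\Gamma(C,E_L)$, and the two bundles differ only at $x$. This gives
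\begin{equation}\label{eq:det}
n\,\delta(L)=-(q-1)\det R\Gamma(C,E_L).
\end{equation}

\begin{Lemma}\label{la:ample}
Let $w$ be proper. After raising the level, $\bar Z_w$ is a projective scheme, and every combination of $\delta_0,\dots,\delta_{n-1}$ with positive rational coefficients is ample.
\end{Lemma}

\begin{Proof}
Write $E_j=E_{M_j}$ for $0\leq j<n$. At geometric points of $\bar Z_w$, these bundles lie in a bounded family, which does not change when we raise the level. We use the following fact repeatedly: a homomorphism between members of given bounded families is zero if it vanishes along a divisor of sufficiently large degree.

Choose a multiple $N_1$ of $N$ such that all $E_j(N_1)$ are globally generated and have vanishing $H^1$. Raise the level to $N_1+N_2$, where $N_2$ is a much larger multiple of $N$. Then $H^0(C,E_j(N_1))$ is a subbundle of $E_j(N_1)/E_j(-N_2)$, which is trivialised by the level structure. This defines a morphism $f_j$ from $\bar Z_w$ to a Grassmannian. Since $E_j(N_1)/E_j$ is also trivialised, the Pl\"ucker bundle pulls back to $-\det R\Gamma(C,E_j)$. By \eqref{eq:det}, this is a positive multiple of $\delta_j$.

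Suppose that two geometric points, with bundles $E_j$ and $E_j'$, have the same image under every $f_j$. This identifies $H^0(E_j(N_1))$ and $H^0(E'_j(N_1))$ with one space $H$. The kernel of $H\otimes\cO\to E_j(N_1)$ lies in a bounded family independent of $N_2$. Its map to $E_j'(N_1)$ vanishes along $N_1+N_2$, so it is zero. By symmetry we obtain isomorphisms $E_j\to E_j'$ respecting the level structures.

By the same fact, these isomorphisms respect the action of $\cD$, the maps $\varphi$ and the inclusions between the $E_j$. So the two points are isomorphic. For the same reason, points have no non-trivial automorphisms.

Thus $\bar Z_w$ is a proper algebraic space, and $(f_0,\dots,f_{n-1})$ is a finite morphism to a product of Grassmannians. Both claims follow.
\end{Proof}

\section{A vanishing theorem for the strata}\label{sec:vanishing}

We keep the place $v$ fixed. No assumption is made on the size of its residue field.

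\subsection{Straight elements}

An element $y\in W$ is \emph{straight} if $|y^r|=r|y|$ for all $r\geq1$. A straight element $y\neq1$ has infinite order. Its reduced words therefore contain every generator, so $|y|\geq n$.

\begin{Lemma}\label{la:affine}
Let $y$ be straight and proper. After raising the level, $Z_y$ is affine.
\end{Lemma}

\begin{Proof}
Fix $r\geq1$. Put $z=y^r$, and put $M'_\bullet=\Phi^rM_\bullet$ on $\bar Z_y$. At a point of $Z_{y'}$ with $y'\leq y$, any two consecutive chains $\Phi^iM_\bullet,\Phi^{i+1}M_\bullet$ are in position $y'$. Since $y$ is straight, $\pos(M_\bullet,M'_\bullet)$ is at most $z$. It has length at most $r|y'|$, and it equals $z$ if $y'=y$. So $Z_y$ is exactly the locus where this position equals $z$.

Fix $j$, and choose $m$ and $m'$ with $M_m\subset M'_j\subset M_{m'}$ on all of $\bar Z_y$. Put
\[
A=\{z(i):i\leq j\}\cap(m,m'].
\]
At every point, the subbundle $M'_j/M_m$ of the filtered bundle $M_{m'}/M_m$ lies in the Schubert variety indexed by $A$. Its extremal Pl\"ucker coordinate is therefore a well-defined map
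\[
h_j:\det(M'_j/M_m)\to\bigotimes_{i\in A}M_i/M_{i-1},
\]
which is non-zero exactly on the open Schubert cell. The position of two chains is determined by the cells of the individual lattices. Hence $h=h_0\cdots h_{n-1}$ is non-zero exactly on $Z_y$.

The section $h_j$ belongs to a line bundle of class
\[
(1+Q+\dots+Q^{r-1})\,\delta_j+\sum_{i\in A}\lambda_i-\sum_{m<i\leq j}\lambda_i.
\]
After cancellation, at most $2|z|=2r|y|$ terms remain in the two sums. By \eqref{eq:delta}, each is of the form $\pm(\delta_{i-1}-\delta_i)/(Q-1)$. The coefficient of the first term grows exponentially in $r$. So for large $r$ the class of $h$ is a combination of $\delta_0,\dots,\delta_{n-1}$ with positive coefficients. It is ample by Lemma~\ref{la:ample}, and hence $Z_y$ is affine.
\end{Proof}

\subsection{Arbitrary elements}

Write $w\to w'$ if $w'$ is obtained from $w$ by successive conjugations by elements of $\Sigma$, none of which increases the length.

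\begin{Theorem}[He--Nie \cite{HN}, {\cite[Theorem 2.3]{He}}]\label{th:hn}
For every $w\in W$ we have $w\to uy$, where $uy$ has minimal length in its conjugacy class and the following holds for some $J\subsetneq\Sigma$. The element $u$ lies in $W_J$. The element $y$ is straight, has minimal length in $W_JyW_J$, and satisfies $yJy^{-1}=J$.
\end{Theorem}

We will use Artin vanishing in the following form: a smooth affine variety of pure dimension $e$ has no compactly supported cohomology in degrees below $e$.

\begin{Proposition}\label{prop:vanishing}
If $w$ is proper, then $H^i_c(Z_w)=0$ for $i<\min(|w|,n)$.
\end{Proposition}

\begin{Proof}
We use induction on $|w|$. The first two steps are the reduction method of \cite[Theorem~1.6]{DL}. It applies here because, by the construction in section~\ref{sec:shtukas}, any other chain of the same volume in $M[1/t]$ defines a flagged shtuka.

\emph{Conjugation preserving the length.} Suppose that $|sws|=|w|$ and $sws\neq w$. After exchanging $w$ and $sws$ if necessary, we have $w=sw'$ and $sws=w's$ with $|w'|=|w|-1$.

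For $a,b\in W$, let $\bar Z(a,b)$ be the stack of flagged shtukas with a second chain $M'_\bullet$ satisfying
\[
\pos(M_\bullet,M'_\bullet)\leq a,\qquad\pos(M'_\bullet,\Phi M_\bullet)\leq b.
\]
The rule $(M_\bullet,M'_\bullet)\mapsto(M'_\bullet,\Phi M_\bullet)$ gives $\bar Z(s,w')\simeq\bar Z(w',s)$. These stacks map properly onto $\bar Z_w$ and $\bar Z_{sws}$, and bijectively over the open strata. Hence $Z_w\simeq Z_{sws}$, and $w$ is proper if and only if $sws$ is.

\emph{Conjugation lowering the length.} Suppose that $w=sw's$ with $|w'|=|w|-2$. On $Z_w$ there are unique chains $M'_\bullet$ and $M''_\bullet$ such that the consecutive positions in the sequence $M_\bullet,M'_\bullet,M''_\bullet,\Phi M_\bullet$ are $s,w',s$. The three chains $M''_\bullet$, $\Phi M_\bullet$ and $\Phi M'_\bullet$ lie on one projective line, and the middle one differs from the other two.

We map a point to the flagged shtuka defined by $M'_\bullet$. On perfect schemes, this makes the closed locus $M''_\bullet=\Phi M'_\bullet$ a bundle of affine lines over $Z_{w'}$. It makes the complement a bundle of projective lines, with two disjoint sections removed, over $Z_{w's}$. The compactly supported direct images are constant. They lie in degree $2$ in the first case, and in degrees $1$ and $2$ in the second. Both $w'$ and $w's$ are proper, so the claim for $w$ follows by induction.

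By Theorem~\ref{th:hn}, it remains to treat $w=uy$ as in that theorem.

\emph{The case $y=1$.} Then $u$ has minimal length in its conjugacy class in $W_J$, a product of symmetric groups. So it is a product of distinct generators. By Lemma~\ref{la:spherical}, the stratum $Z_u$ is a disjoint union of Deligne--Lusztig varieties of Coxeter type. These are affine \cite{Lus1}, and Artin vanishing applies.

\emph{The case $y\neq1$.} Since $y\leq uy$, the element $y$ is proper. We raise the level so that $Z_y$ is affine. Forgetting the lattices $M_j$ with $s_j\in J$ maps all the strata $Z_{u'y}$, $u'\in W_J$, to one stack $Z^J$. It classifies partial chains whose position relative to their image under $\Phi$ is $W_JyW_J=W_Jy$.

Since $yJy^{-1}=J$, this position identifies the graded pieces of the partial chain with those of its image under $\Phi$, up to a permutation. By Lang's theorem, the graded pieces and these Frobenius structures become constant on a finite \'etale Galois cover $B\to Z^J$. Hence
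\[
Z_{u'y}\times_{Z^J}B\simeq B\times\mathrm{DL}(u')\qquad\text{for all }u'\in W_J.
\]
Here $\mathrm{DL}(u')$ is a Deligne--Lusztig variety for a product of general linear groups, with a Frobenius which permutes the factors.

The variety $\mathrm{DL}(1)$ is finite and non-empty. So $B$ is, on perfect schemes, open and closed in a finite \'etale cover of $Z_y$. By Artin vanishing, $H^i_c(B)=0$ for $i<|y|$. The K\"unneth formula and the Hochschild--Serre spectral sequence give the same vanishing for $Z_{uy}$. Finally, $|y|\geq n$.
\end{Proof}

\section{Changing the place}\label{sec:place}

From now on we assume \eqref{eq:R}. Put $\kappa=\lfloor\sqrt{n-1}\rfloor$ and
\[
\mu=(\underbrace{1,\dots,1}_{\kappa},0,\dots,0,\underbrace{-1,\dots,-1}_{\kappa}),\qquad Y=Y_\mu.
\]
Since $\kappa<\sqrt n$, Theorem~\ref{th:lau} shows that $Y\to C^\circ$ is proper. We write $H^{\leq i}$ for the sum of the cohomology groups in degrees at most $i$.

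\begin{Proposition}\label{prop:lefschetz}
Let $v\in V$ be good, let $x\in C^\circ(k)$ lie above $v$ and let $i\leq n-2$. An eigensystem $\theta$ of $\T^V$ occurs in $H^{\leq i}(Y_x)$ if and only if it occurs in $H^{\leq i}(\Gamma_v)$.
\end{Proposition}

\begin{Proof}
We compare $Y_x$ with $\Gamma_v$ in three steps.

\emph{Adding flags.} Let $Z$ be the stack of flagged shtukas whose underlying shtuka lies in $Y_x$. It is a bundle of flag varieties over $Y_x$, so it is proper, and it is a finite union of strata $Z_w$. Its cohomology is free over $H^*(Y_x)$ on monomials in the Chern classes of the bundles $M_j/M_{j-1}$. These bundles are preserved by the Hecke correspondences. So $\theta$ occurs in $H^{\leq i}(Y_x)$ if and only if it occurs in $H^{\leq i}(Z)$.

\emph{Removing strata.} Put
\[
Z'=\bigcup_{|w|\leq n-1}Z_w,\qquad Z''=\bigcup_{J\subsetneq\Sigma}Z_J.
\]
An element $w$ of length at most $n-1$ lies in some $W_J$, so $Z'\subset Z''$.

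We claim that also $Z'\subset Z$. For $w$ as above, choose $j\leq0<j+n$ with $s_j\notin J$. On $Z_w$, both $M_0$ and $\Phi M_0$ lie between $M_j$ and $t^{-1}M_j$. Their relative position therefore has $c$ entries equal to $1$, $c$ entries equal to $-1$ and all others zero, where
\[
c=\#\{e\leq0:w(e)>0\}.
\]
The permutation $w$ of $\{j+1,\dots,j+n\}$ has at least $c^2$ inversions. Hence $c^2\leq n-1$ and $c\leq\kappa$, which proves the claim.

The complement of $Z'$ in either $Z$ or $Z''$ is a finite union of strata $Z_w$ with $w$ proper and $|w|\geq n$. By Proposition~\ref{prop:vanishing}, it has no compactly supported cohomology in degrees below $n$. As $Z$ and $Z''$ are proper, restriction gives Hecke-equivariant isomorphisms
\[
H^a(Z)\cong H^a(Z')\cong H^a(Z'')\qquad\text{for }a\leq n-2.
\]

\emph{Passing to the building.} We have $Z_J\cap Z_{J'}=Z_{J\cap J'}$. The closed cover of $Z''$ by the $Z_J$ with $|J|=n-1$ therefore gives a spectral sequence
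\[
E_1^{a,b}=\bigoplus_{|J|=n-1-a}H^b(Z_J)\ \Rightarrow\ H^{a+b}(Z'').
\]
By Lemma~\ref{la:spherical}, the odd rows vanish. The Schubert classes give
\[
H^{2e}(Z_J)=\bigoplus_{y\in W_J,\ |y|=e}\Map(\cS_J,\Lambda).
\]
On a smaller flag variety $\mathrm{Fl}_{J'}$, the Schubert class of $y$ restricts to the Schubert class of $y$ if $y\in W_{J'}$, and to zero otherwise.

So row $2e$ is a direct sum over those $y$ of length $e$ which lie in some $W_J$. The summand of $y$ is the cochain complex of $\Gamma_v\backslash X_v^y$. Here $X_v^y$ is the subcomplex of $X_v$ spanned by the vertices of the types $j$ for which $s_j$ does not appear in $y$.

If $c$ generators appear in $y$, then $c\leq e$ and $X_v^y$ has dimension $n-1-c$. Type-selected subcomplexes of buildings are shellable \cite{Bj}, so $X_v^y$ is $(n-2-c)$-connected. Restriction thus gives a Hecke-equivariant isomorphism $H^a(\Gamma_v)\cong H^a(\Gamma_v\backslash X_v^y)$ for $a\leq n-2-c$.

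It follows that, for $a+b\leq n-2$, the module $E_2^{a,b}$ is a direct sum of copies of $H^a(\Gamma_v)$, with exactly one copy if $b=0$. If $\theta$ does not occur in $H^{\leq i}(\Gamma_v)$, it therefore does not occur in $H^{\leq i}(Z'')$.

Conversely, let $a\leq i$ be minimal with $H^a(\Gamma_v)_\theta\neq0$. The $\theta$-part of the second page vanishes in total degrees below $a$. Hence $(E_2^{a,0})_\theta$ survives, and $H^a(Z'')_\theta\neq0$.
\end{Proof}

\begin{Theorem}\label{th:place}
Let $v,v'\in V$ be good places and let $i\leq n-2$. The same eigensystems of $\T^V$ occur in $H^{\leq i}(\Gamma_v)$ and in $H^{\leq i}(\Gamma_{v'})$.
\end{Theorem}

\begin{Proof}
The morphism $f:Y\to C^\circ$ is \'etale locally a constant family, so it is locally acyclic. It is also proper. Hence the sheaves $R^af_*\Lambda$ on the connected curve $C^\circ_k$ are locally constant, and their stalks are the groups $H^a(Y_x)$.

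A Hecke operator at a place outside $V$ is an endomorphism of these sheaves on the complement of that place. It extends uniquely to all of $C_k^\circ$. So the stalks above $v$ and $v'$ are isomorphic as $\T^V$-modules. Now apply Proposition~\ref{prop:lefschetz} at both places.
\end{Proof}

\section{Group homology}\label{sec:homology}

We now return to $\Gamma_\infty=\Gamma(N)$, with $\infty\in V$.

\subsection{Hecke eigenvalues}

\begin{Proof}[of Theorem~\ref{th:hecke}]
Let $\theta$ occur in $H^i(\Gamma_\infty)$ with $i\leq n-2$, and let $v\notin V$. We must show that $\theta_v$ is the trivial spectrum.

By Theorem~\ref{th:place}, the restriction of $\theta$ to $\T^{V\cup\{v\}}$ occurs in $H^*(\Gamma_v)$. Apply Lemma~\ref{la:lift} to $\Gamma_\infty$ and to $\Gamma_v$, and call the resulting representations $\pi$ and $\pi'$. Frobenius elements at places outside $V\cup\{v\}$ have the same spectrum under $\bar\rho_\pi$ and $\bar\rho_{\pi'}$. By Chebotarev's theorem, the same is true of every element of the Galois group.

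A Frobenius element at $v$ has spectrum $\theta_v$ under $\bar\rho_\pi$, and the trivial spectrum under $\bar\rho_{\pi'}$. Hence $\theta=\theta_0$.
\end{Proof}

\subsection{The trivial eigensystem}

\begin{Proposition}\label{prop:ribet}
Assume that $\ell\nmid\Delta_V$. Let $\pi$ be an automorphic representation which is spherical outside $V$ and whose Hecke eigenvalues reduce to $\theta_0$. Then $\pi$ is a character of the reduced norm.
\end{Proposition}

\begin{Proof}
In this proof, $\chi$ denotes the cyclotomic character modulo $\ell$. Its image is generated by $q=\chi(g_0)$ for some $g_0$. Since $\ell\nmid\Delta_V$, the elements $1,q,\dots,q^{n-1}$ of $\Lambda$ are distinct.

By Chebotarev's theorem, every $g$ has spectrum $(1,\chi(g),\dots,\chi(g)^{n-1})$ under $\bar\rho_\pi$. So the finite group $\bar\rho_\pi(\ker\chi)$ consists of scalar multiples of unipotent matrices. Its projective image is an $\ell$-group, so it is the product of a group of scalars and a unique Sylow $\ell$-subgroup. The latter is normal in the image of the semisimple representation $\bar\rho_\pi$, hence trivial.

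Thus $\ker\chi$ acts by scalars, and $\bar\rho_\pi$ is a sum of characters whose ratios are trivial on $\ker\chi$. Evaluating at $g_0$, we find a character $\psi$ with
\[
\bar\rho_\pi=\psi\oplus\psi\chi\oplus\dots\oplus\psi\chi^{n-1}.
\]

Let $r$ be as in Theorem~\ref{th:galois}, and suppose that its dimension $m$ is at least $2$. Let $j$ be maximal such that $\psi\chi^j$ appears in the reduction of $r$. The eigenvalues of $r(g_0)$ have distinct reductions. Take an eigenvector whose eigenvalue reduces to $\psi\chi^j(g_0)$. Since $r$ is irreducible, this vector generates a stable lattice.

The reduction of this lattice is generated by the image of the eigenvector. Its only irreducible quotient is therefore $\psi\chi^j$. As $m\geq2$, it has a two-dimensional quotient which is a non-split extension of $\psi\chi^j$ by some $\psi\chi^{j'}$ with $j'<j$. This extension is unramified outside $V$. With $e=j-j'$, we obtain
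\[
H^1(C\setminus V,\Lambda(-e))\neq0,\qquad 1\leq e\leq n-1.
\]

We show that this is impossible. Geometric Frobenius acts on $\Lambda(-e)$ by $q^e\neq1$. So the group above consists of the Frobenius invariants in $H^1((C\setminus V)_k,\Lambda(-e))$. The eigenvalues of Frobenius there are the reductions of numbers $q^e\alpha$ of two kinds. Either $\alpha$ is a reciprocal root of $P$, or $\alpha^{\deg v}=q_v$ for some $v\in V$. If such an eigenvalue equals $1$, then $\ell$ divides $P(q^e)$ or $q_v^{e+1}-1$. Both divide $\Delta_V$, a contradiction.

Hence $m=1$, and the claim follows from Theorem~\ref{th:galois}.
\end{Proof}

\begin{Proof}[of Theorem~\ref{th:main}]
Let $\ell$ be a prime not dividing $\Delta_V$; in particular $\ell\neq p$. After adding a ramified place to $N$, we may assume that $N\neq0$. We first treat $\Gamma(N)=\Gamma_\infty$. The Hecke operators outside $V$ are available because all other places are good.

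The complex $C^\bullet(\Z_\ell)$ of \eqref{eq:cochains} is the direct sum of its localisations at the maximal ideals of $\T^V$. Let $\mathfrak m$ be the kernel of $\theta_0$. By Proposition~\ref{prop:ribet}, every element of $\Map(\cS_J,\Z_\ell)_{\mathfrak m}$ extends by zero to a function of the reduced norm. It is therefore constant on $\cS_J$. Being a direct summand which contains the constants, this module consists exactly of the constant functions.

So $C^\bullet(\Z_\ell)_{\mathfrak m}$ is the cochain complex of a single simplex. Hence $H^i(\Gamma(N))_{\theta_0}=0$ for $i>0$. By Theorem~\ref{th:hecke}, no other eigensystem occurs in degrees below $n-1$. We conclude that
\[
H^i(\Gamma(N);\F_\ell)=0\qquad\text{for }0<i<n-1.
\]

The quotient $\Gamma(0)/\Gamma(N)$ embeds in the unit group of $\cD/N\cD$. Every prime dividing the order of this group divides $|\Gl_n(\F_{q_v})|$ for some $v\in V$. So $[\Gamma:\Gamma(N)]$ is prime to $\ell$, and by transfer the same vanishing holds for $\Gamma$.

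Thus $H_i(\Gamma;\Z)\otimes\F_\ell=0$ for $0<i<n-1$ and all $\ell\nmid\Delta_V$. The groups $H_i(\Gamma;\Z)$ are finitely generated, which proves the theorem.
\end{Proof}

\begin{Remark}
Without \eqref{eq:R}, let $s$ be the least of the integers $\sum_v\{m\inv_v(D)\}$ for $0<m<n$. If $s<\sqrt n$, we can take $\kappa=s-1$ in section~\ref{sec:place} and let $Z'$ consist of the strata of length less than $s^2$. The same arguments then prove Theorems~\ref{th:main} and~\ref{th:hecke} in degrees $i\leq s^2-2$.
\end{Remark}

\subsection{Coboundary expansion}

A family of finite complexes is a family of \emph{coboundary expanders} over $\F_\ell$ in degree $i$ if there is an $\varepsilon>0$ with the following property. For every $i$-cochain $c$, the normalised weight of its coboundary is at least $\varepsilon$ times the distance from $c$ to the reduced coboundaries.

For every $n$ and all sufficiently large $q$, the finite simplicial quotients of the building of $\Sl_n(\F_q(\!(t)\!))$ satisfy this inequality in degrees $i\leq n-3$ with cocycles in place of coboundaries. The constant does not depend on the quotient. This is proved in \cite{EK} for $\F_2$, and in \cite{KM,DD} for arbitrary abelian coefficients.

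\begin{Proof}[of Corollary~\ref{cor:expanders}]
By Dirichlet's theorem, there are arbitrarily large primes $q$ which are primitive roots modulo $\ell$. Since $\ell-1>n$, the prime $\ell$ does not divide $|\Gl_n(\F_q)|$.

Let $K=\F_q(t)$. Let $D$ have each of the invariants $1/n$ and $-1/n$ at $\lceil\sqrt n\rceil$ finite rational places, and let it be split elsewhere. Let $V$ consist of these places and $\infty$. Then \eqref{eq:R} holds and $\ell\nmid\Delta_V$.

Fix a ramified place $v$ and put $\Gamma_j=\Gamma((j+j_0)v)$. These are normal subgroups of $\Gamma(0)$ with trivial intersection, so for large $j_0$ all the quotients $\Gamma_j\backslash X_\infty$ are simplicial complexes. By Theorem~\ref{th:main}, their reduced $\F_\ell$-cohomology vanishes below degree $n-1$. In these degrees every cocycle is a coboundary, and the inequality quoted above gives the result.
\end{Proof}

\begin{thebibliography}{ABFG}

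\bibitem[ABFG]{ABFG} M.~Abert, N.~Bergeron, M.~Fr\k{a}czyk, and D.~Gaboriau. On homology torsion growth. \emph{J. Eur. Math. Soc.}, 27, 2025.

\bibitem[AHab]{AHa} E.~Arasteh Rad and S.~Habibi. Local models for the moduli stacks of global $G$-shtukas. \emph{Math. Res. Lett.}, 26, 2019.

\bibitem[AHar]{AH} E.~Arasteh Rad and U.~Hartl. Uniformizing the moduli stacks of global $G$-shtukas. \emph{Int. Math. Res. Not.}, 2021.

\bibitem[Bj\"o]{Bj} A.~Bj\"orner. Some combinatorial and algebraic properties of Coxeter complexes and Tits buildings. \emph{Adv. Math.}, 52, 1984.

\bibitem[Boy]{Boy} P.~Boyer. Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor. \emph{J. Inst. Math. Jussieu}, 18, 2019.

\bibitem[BR]{BR} A.~I. Badulescu and Ph.~Roche. Global Jacquet--Langlands correspondence for division algebras in characteristic $p$. \emph{Int. Math. Res. Not.}, 2017.

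\bibitem[Cas]{Cas} W.~Casselman. On a $p$-adic vanishing theorem of Garland. \emph{Bull. Amer. Math. Soc.}, 80, 1974.

\bibitem[CE]{CE} F.~Calegari and M.~Emerton. Homological stability for completed homology. \emph{Math. Ann.}, 364, 2016.

\bibitem[CHT]{CHT} L.~Clozel, M.~Harris, and R.~Taylor. Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. \emph{Publ. Math. IH\'ES}, 108, 2008.

\bibitem[CKP]{CKP} Y.-G. Choi, W.~Kim, and J.~Park. On properness of moduli stacks of $D^\times$-shtukas over ramified legs. arXiv:2505.18977.

\bibitem[CL]{CL} M.~Chapman and A.~Lubotzky. Stability of homomorphisms, coverings and cocycles II: examples, applications and open problems. \emph{Adv. Math.}, 2025.

\bibitem[CS]{CS} A.~Caraiani and P.~Scholze. On the generic part of the cohomology of compact unitary Shimura varieties. \emph{Ann. of Math.}, 186, 2017.

\bibitem[DD]{DD} Y.~Dikstein and I.~Dinur. Coboundary and cosystolic expansion without dependence on dimension or degree. In \emph{APPROX/RANDOM}, 2024.

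\bibitem[DL]{DL} P.~Deligne and G.~Lusztig. Representations of reductive groups over finite fields. \emph{Ann. of Math.}, 103, 1976.

\bibitem[EK]{EK} S.~Evra and T.~Kaufman. Bounded degree cosystolic expanders of every dimension. In \emph{STOC}, 2016.

\bibitem[Ess]{Ess} J.~Essert. A geometric construction of panel-regular lattices in buildings of types $\tilde A_2$ and $\tilde C_2$. arXiv:0908.2713.

\bibitem[Fr\k{a}]{Fra} M.~Fr\k{a}czyk. Growth of mod-$2$ homology in higher-rank locally symmetric spaces. \emph{Duke Math. J.}, 171, 2022.

\bibitem[Gar]{Gar} H.~Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. \emph{Ann. of Math.}, 97, 1973.

\bibitem[GK]{GK} W.~Goldring and J.-S. Koskivirta. Strata Hasse invariants, Hecke algebras and Galois representations. \emph{Invent. Math.}, 217, 2019.

\bibitem[He]{He} X.~He. Geometric and homological properties of affine Deligne--Lusztig varieties. \emph{Ann. of Math.}, 179, 2014.

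\bibitem[HN]{HN} X.~He and S.~Nie. Minimal length elements of extended affine Weyl groups. \emph{Compos. Math.}, 150, 2014.

\bibitem[Iha]{Iha} Y.~Ihara. On modular curves over finite fields. In \emph{Discrete subgroups of Lie groups and applications to moduli}. Oxford University Press, 1975.

\bibitem[KKL]{KKL} T.~Kaufman, D.~Kazhdan, and A.~Lubotzky. Isoperimetric inequalities for Ramanujan complexes and topological expanders. \emph{Geom. Funct. Anal.}, 26, 2016.

\bibitem[KM]{KM} T.~Kaufman and D.~Mass. Unique-neighbor-like expansion and group-independent cosystolic expansion. In \emph{ISAAC}, 2021.

\bibitem[LafL]{Laf} L.~Lafforgue. Chtoucas de Drinfeld et correspondance de Langlands. \emph{Invent. Math.}, 147, 2002.

\bibitem[LafV]{VL} V.~Lafforgue. Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale. \emph{J. Amer. Math. Soc.}, 31, 2018.

\bibitem[Lau]{Lau} E.~Lau. On degenerations of $\mathcal D$-shtukas. \emph{Duke Math. J.}, 140, 2007.

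\bibitem[Lus76]{Lus1} G.~Lusztig. Coxeter orbits and eigenspaces of Frobenius. \emph{Invent. Math.}, 38, 1976.

\bibitem[Lus89]{Lus2} G.~Lusztig. Affine Hecke algebras and their graded version. \emph{J. Amer. Math. Soc.}, 2, 1989.

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L. Waldspurger. Le spectre r\'esiduel de $\mathrm{GL}(n)$. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 22, 1989.

\bibitem[PR]{PR} G.~Prasad and A.~S. Rapinchuk. Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre. arXiv:0809.1622.

\bibitem[Rap]{Rap} A.~S. Rapinchuk. The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density. arXiv:2603.27472.

\bibitem[Rib]{Rib} K.~A. Ribet. A modular construction of unramified $p$-extensions of $\Q(\mu_p)$. \emph{Invent. Math.}, 34, 1976.

\bibitem[Var]{Var} Y.~Varshavsky. Moduli spaces of principal $F$-bundles. \emph{Selecta Math.}, 10, 2004.

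\bibitem[Wit]{Wit} S.~Witzel. On panel-regular $\tilde A_2$ lattices. arXiv:1608.07141.

\end{thebibliography}
\end{document}
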